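\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newcommand\Hb{\mathbb{H}}
\newcommand\R{\mathbb{R}}
\newcommand\Q{\mathbb{Q}}
\newcommand\Z{\mathbb{Z}}
\newcommand\E{\mathbb{E}}
\newcommand\OO{\mathcal{O}}
\newcommand\FF{\mathcal{F}}
\newcommand\HH{\mathcal{H}}
\newcommand\TT{\mathcal{T}}
\newcommand\qq{\mathfrak{q}}
\newcommand\mm{\mathfrak{m}}
\newcommand\SL{\mathrm{SL}}
\newcommand\GL{\mathrm{GL}}
\newcommand\PGL{\mathrm{PGL}}
\DeclareMathOperator{\vol}{vol}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title[An Explicit Spectral Gap for Nonarithmetic Groups]{An Explicit Spectral Gap for Congruence Subgroups of Nonarithmetic Fuchsian Groups}
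\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Selberg eigenvalue conjecture, triangle group, Veech group, modular embedding}
\subjclass[2020]{11F72 (primary); 11F06, 58J50 (secondary)}

\begin{abstract}
We prove an analogue of Selberg's $3/16$ theorem, with an explicit constant and up to finitely many exceptions, for nonarithmetic Fuchsian lattices with a modular embedding whose Lyapunov exponents sum to less than $64/39$. This class includes every nonarithmetic lattice Veech group in genus two. For the Hecke triangle group $G_5$, we show that the Laplacian eigenfunctions of eigenvalue at most $1/169$ on all congruence subgroups together span a finite-dimensional space. The spectral gap previously known for these groups, which is due to Varj\'u, is not explicit.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a lattice in $\SL_2(\R)$ containing $-I$, and let $\Gamma^{(2)}$ be the subgroup generated by squares. Suppose that $\Gamma$ is semiarithmetic, meaning that the traces of $\Gamma^{(2)}$ are algebraic integers and generate a totally real number field $K$. The $K$-span $B$ of $\Gamma^{(2)}$ is a quaternion algebra, and $\Gamma^{(2)}$ lies in the group $\OO^1$ of elements of norm one of a maximal order $\OO$ of $B$. For a nonzero integral ideal $\qq$ of $K$, set
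\[\OO^1(\qq) = \{\gamma \in \OO^1 : \gamma - 1 \in \qq\OO\}, \qquad \Gamma(\qq) = \Gamma \cap \OO^1(\qq).\]
A congruence subgroup of $\Gamma$ is a subgroup that contains some $\Gamma(\qq)$.

Let $r$ be the number of real places at which $B$ splits. The group $\Gamma$ is arithmetic precisely when $r = 1$, and we assume throughout that $r \geq 2$. As $\Gamma$ normalises $B$, it maps to $B^{\times}/K^{\times}$. A choice of splittings therefore associates to $\gamma \in \Gamma$ its Galois conjugates $\gamma_1 = \gamma, \gamma_2, \ldots, \gamma_r \in \PGL_2(\R)$. A \emph{modular embedding} consists of holomorphic maps $f_2,\ldots,f_r : \Hb \to \Hb$ such that, for a suitable choice of splittings,
\[f_j(\gamma z) = \gamma_j f_j(z) \qquad \text{for all $\gamma \in \Gamma$ and $z \in \Hb$.}\]
Triangle groups and lattice Veech groups have modular embeddings; see \cite{CW,Kuc,MZ}. The functions
\[u_j(z) = \frac{|f_j'(z)|^2 \, \Im(z)^2}{\Im(f_j(z))^2}\]
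are $\Gamma$-invariant, and they take values in $[0,1]$ by the Schwarz--Pick lemma. Their mean values are the Lyapunov exponents of the Galois conjugates. Including the exponent $1$ of $\Gamma$ itself, these sum to
\begin{equation}\label{Ldef}
L(\Gamma) = 1 + \sum_{j = 2}^{r} \frac{1}{\vol(\Gamma \backslash \Hb)} \int_{\Gamma \backslash \Hb} u_j(z) \, dz.
\end{equation}
Here and below, $dz$ denotes hyperbolic measure.

We write $\Delta = y^2(\partial_x^2 + \partial_y^2)$, and we call $\lambda$ an eigenvalue if $\Delta F + \lambda F = 0$ has a nonzero square-integrable solution. Let $\lambda_1(\Gamma) > 0$ be the bottom of the spectrum of $-\Delta$ on functions of mean zero on $\Gamma \backslash \Hb$. For congruence subgroups of $\SL_2(\Z)$, Selberg \cite{Sel} showed that $\lambda_1 \geq 3/16$, which Kim and Sarnak \cite[Appendix 2]{Kim} improved to $975/4096$. Their methods rest on Kloosterman sums and on Hecke theory respectively, and neither is available for a nonarithmetic lattice. We address the problem of finding a numerical bound in this case.

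\subsection{Results}

Set $\lambda_{\ast} = \min\{\lambda_1(\Gamma), 1/4\}$.

\begin{theorem}\label{mainthm}
Let $\Gamma$ be a nonarithmetic semiarithmetic lattice with a modular embedding. Suppose that $L(\Gamma) < 64/39$, and let
\begin{equation}\label{cdef}
c(\Gamma) = \frac{\lambda_{\ast}}{4(r - 1)^2} \left(\frac{64}{39} - L(\Gamma)\right)^2.
\end{equation}
Then the eigenfunctions of eigenvalue at most $c(\Gamma)$ on $\Gamma(\qq) \backslash \Hb$, as $\qq$ runs over all nonzero integral ideals, span a finite-dimensional space of functions on $\Hb$.

If moreover $\Gamma \subset \OO^1$, then there is a nonzero ideal $\qq_0$ such that $\lambda_1(\Gamma(\qq)) > c(\Gamma)$ for all $\qq$ coprime to $\qq_0$.
\end{theorem}

For triangle groups, every quantity in \eqref{cdef} can be evaluated. Let $G_n$ be the Hecke triangle group generated by $z \mapsto -1/z$ and $z \mapsto z + 2\cos(\pi/n)$.

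\begin{corollary}\label{trianglecor}
Theorem \ref{mainthm} applies to $G_5$, $G_8$, $G_{10}$, and $G_{12}$, with
\[c(G_5) = c(G_8) = \frac{1}{169}, \qquad c(G_{10}) > \frac{1}{805}, \qquad c(G_{12}) > \frac{1}{83}.\]
In particular, $\lambda_1(G_5(\qq)) > 1/169$ for all ideals $\qq$ of $\Z[(1 + \sqrt{5})/2]$ coprime to a fixed ideal. The theorem also applies, with $\lambda_{\ast} = 1/4$, to the cocompact triangle groups of signature $(2,3,n)$ for
\[n \in \{13, 15, 17, 19, 20, 21, 22, 26, 28, 32, 36, 42, 48, 60\}.\]
For example, $c(\Gamma) > 1/65$ when $n = 13$.
\end{corollary}

The next corollary covers infinitely many commensurability classes.

\begin{corollary}\label{Veechcor}
Theorem \ref{mainthm} applies to every nonarithmetic lattice Veech group in genus two. For those arising from a one-form with a double zero \cite{Cal,McM03}, and for the nonarithmetic Veech groups of the Prym eigenforms with a single zero in genus three and four \cite{McM06}, it applies with $c(\Gamma) \geq 4\lambda_{\ast}/169$.
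\end{corollary}

The existence of some spectral gap goes back to the method of Bourgain and Gamburd \cite{BG}. For Zariski-dense subgroups of $\SL_2$ over a ring of integers, such as $G_5$, Varj\'u \cite{Var} proved expansion modulo squarefree ideals coprime to a fixed ideal. This gives a positive but unspecified lower bound for $\lambda_1(\Gamma(\qq))$. Kowalski \cite{Kow} made that method explicit for subgroups of $\SL_2(\Z)$ and prime moduli, and the resulting constants are extremely small.

Numerical gaps of a reasonable size were obtained by Gamburd \cite{Gam}, Magee \cite{Mag}, and Calder\'on and Magee \cite{CM}, following Sarnak and Xue \cite{SX}. Those results concern subgroups of large critical exponent inside an arithmetic lattice of rank one. A nonarithmetic lattice is contained in no arithmetic lattice of $\SL_2(\R)$, so they do not apply to it. We know of no earlier numerical bound for the groups in Theorem \ref{mainthm}.

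Our result has two limitations. It says nothing when $L(\Gamma) \geq 64/39$, as is the case for $G_7$, and we do not determine the finite-dimensional exceptional space or the ideal $\qq_0$.

\subsection{Idea of Proof}

An infinite supply of small eigenvalues produces congruence representations $\rho$ of growing dimension whose matrix coefficients $\phi(\gamma)$ decay slowly along $\Gamma$. By strong approximation, these representations extend to an arithmetic lattice $\Lambda$ in $\SL_2(\R)^r$. The function $|\phi|^2$ is a nonnegative matrix coefficient of $\rho \otimes \overline{\rho}$, so its sum over $\Gamma$ is at most its sum over $\Lambda$. The latter is controlled by the bound $7/64$ towards the Ramanujan conjecture over $K$. The contribution of the constant function is negligible because $\dim \rho$ is large.

This argument gives decay in terms of the displacement of $\gamma$ in $\Hb^r$, whereas the eigenvalue problem involves only its displacement in $\Hb$. The trivial comparison between the two loses a factor of $r$, which is too much. The main step is to show that, in the sense of exponential moments, the loss is close to $L(\Gamma)$. We do this by following Brownian motion through the modular embedding, which reduces the problem to estimating the top of the spectrum of a Schr\"odinger operator on $\Gamma \backslash \Hb$.

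Several of these ideas have antecedents. The use of large dimensions of representations is that of Sarnak and Xue \cite{SX}, and passing to tensor powers is standard in the study of matrix coefficients \cite{CHH}. Spectral gaps are transferred from an ambient group to a subgroup in the work of Burger and Sarnak \cite{BS} and of Shalom \cite{Sha}. The expression of Lyapunov exponents through the Laplacian of a logarithmic norm is that of Kontsevich and Forni \cite{For}.

\section{The Ambient Arithmetic Lattice}

The closure of $\Gamma^{(2)}$ in the congruence completion of $\OO^1$ is open. This is the strong approximation theorem for semiarithmetic groups \cite[Section 4]{Kuc}. We may therefore fix an ideal $\mm$, divisible by $3$, such that
\begin{equation}\label{strongapprox}
\Gamma(\mm)/\Gamma(\qq) = \OO^1(\mm)/\OO^1(\qq) \qquad \text{for all nonzero $\qq \subset \mm$.}
\end{equation}
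We write $\Gamma_0 = \Gamma(\mm)$ and $\Lambda = \OO^1(\mm)$. Then $\Lambda$ is a torsion-free irreducible lattice in $\SL_2(\R)^r$. A \emph{congruence representation} of $\Lambda$ is a finite-dimensional unitary representation that is trivial on some $\OO^1(\qq)$, and similarly for $\Gamma_0$. By \eqref{strongapprox}, restriction identifies the irreducible congruence representations of $\Lambda$ with those of $\Gamma_0$.

\begin{lemma}\label{dimlemma}
There are only finitely many irreducible congruence representations of $\Lambda$ of each dimension.
\end{lemma}

\begin{proof}
By Jordan's theorem, a representation of dimension $n$ with finite image has abelian image on a subgroup of index at most $J(n)$. Since $\Lambda$ is finitely generated, it has finitely many such subgroups. Each has finite abelianisation by Margulis's normal subgroup theorem \cite[Chapter IV]{Mar}, as $r \geq 2$. All of these representations are therefore trivial on a single subgroup of finite index.
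\end{proof}

From now on, let
\[\kappa = \frac{1}{2} + \frac{7}{64} = \frac{39}{64}.\]

\begin{theorem}[{Blomer and Brumley \cite[Theorem 1]{BB}}]\label{BBthm}
For every nonzero $\qq \subset \mm$, each of the $r$ partial Laplacians $-\Delta_j$ has spectrum contained in $[\kappa(1 - \kappa), \infty)$ on the functions of mean zero in $L^2(\OO^1(\qq) \backslash \Hb^r)$.
\end{theorem}

The result in \cite{BB} is the bound $7/64$ towards the Ramanujan conjecture, at every place, for cuspidal automorphic representations of $\GL_2$ over any number field. The form stated here follows in the usual way. The continuous spectrum is tempered, and the residual spectrum consists of the constants. Every other constituent comes from an infinite-dimensional automorphic representation of $B^{\times}$, which corresponds to a cuspidal representation of $\GL_2$ by \cite{JL}.

Let $d$ denote hyperbolic distance. After changing the splittings, we may assume that $f_j(i) = i$ for each $j$. For $\gamma \in \Lambda$, we set
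\[d_j(\gamma) = d(i, \gamma_j i), \qquad D(\gamma) = \sum_{j = 1}^{r} d_j(\gamma), \qquad D'(\gamma) = \sum_{j = 2}^{r} d_j(\gamma).\]

Finally, let $p_T(x)$ be the kernel of $e^{T\Delta}$ on $\Hb$, as a function of the distance $x$. It is positive and decreasing in $x$, has Gaussian decay for fixed $T$, and satisfies $p_T(0) \ll e^{-T/4}$ for $T \geq 1$. For $s > 1/2$, its Laplace transform is the Green function:
\begin{equation}\label{Green}
\int_{0}^{\infty} e^{s(1 - s)T} p_T(x) \, dT = \frac{1}{2\pi} Q_{s - 1}(\cosh x) \asymp_s e^{-sx} \qquad \text{for $x \geq 1$,}
\end{equation}
where $Q_{s - 1}$ is the Legendre function of the second kind.

\section{Bounds for Matrix Coefficients}

\begin{proposition}\label{matrixprop}
Let $\sigma > \kappa$ and $R \geq 1$. There are constants $C_{\sigma}$ and $C_{\sigma,R}$, the first independent of $R$, such that for every irreducible congruence representation $(\rho,V)$ of $\Lambda$ and all $v,v' \in V$,
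\begin{equation}\label{matrixbound}
\sum_{\substack{\gamma \in \Lambda \\ D(\gamma) \leq R}} \left|\langle \rho(\gamma) v, v' \rangle\right|^2 e^{-\sigma D(\gamma)} \leq \left(C_{\sigma} + \frac{C_{\sigma,R}}{\dim V}\right) \|v\|^2 \|v'\|^2.
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $v$ and $v'$ are unit vectors. Let $\pi = \rho \otimes \overline{\rho}$, $\xi = v \otimes \overline{v}$, and $\xi' = v' \otimes \overline{v'}$, so that
\[\langle \pi(\gamma) \xi, \xi' \rangle = \left|\langle \rho(\gamma) v, v' \rangle\right|^2 \geq 0.\]
Write $\xi = \xi_0 + \xi_1$, where $\xi_0$ is $\Lambda$-invariant and $\xi_1$ is orthogonal to the invariant vectors, and decompose $\xi'$ likewise. By Schur's lemma, the invariants of $V \otimes \overline{V} = \mathrm{End}(V)$ are the scalars, and so $\|\xi_0\| = \|\xi_0'\| = (\dim V)^{-1/2}$.

Fix a continuous function $b \geq 0$ on $\Hb^r$ of integral one, supported where $d(i,z_j) \leq 1$ for every $j$. For $\zeta \in V \otimes \overline{V}$, define
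\[P_{\zeta}(z) = \sum_{\gamma \in \Lambda} b(\gamma^{-1} z) \pi(\gamma) \zeta.\]
Then $P_{\zeta}(\gamma z) = \pi(\gamma) P_{\zeta}(z)$. Since $\sum_{\gamma} b(\gamma^{-1} z)$ is bounded, the $L^2$-norm of $P_{\zeta}$ over $\Lambda \backslash \Hb^r$ is $O(\|\zeta\|)$, uniformly in $\rho$.

Write $D(z,w) = \sum_j d(z_j,w_j)$, and let $k(z,w)$ be equal to $e^{-\sigma D(z,w)}$ if $D(z,w) \leq R + 2r$ and to $0$ otherwise. Let $\mathcal{K}$ be the integral operator on $\Hb^r$ with this kernel. Unfolding gives
\[\langle \mathcal{K} P_{\xi}, P_{\xi'} \rangle = \sum_{\gamma \in \Lambda} \langle \pi(\gamma) \xi, \xi' \rangle \int_{\Hb^r} \int_{\Hb^r} k(z,\gamma w) b(z) b(w) \, dw \, dz.\]
Every term is nonnegative, and the double integral is at least $e^{-2r\sigma} e^{-\sigma D(\gamma)}$ when $D(\gamma) \leq R$. The left-hand side of \eqref{matrixbound} is therefore at most $e^{2r\sigma}$ times
\[\langle \mathcal{K} P_{\xi}, P_{\xi'} \rangle = \langle \mathcal{K} P_{\xi_0}, P_{\xi_0'} \rangle + \langle \mathcal{K} P_{\xi_1}, P_{\xi_1'} \rangle.\]
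The first term is $O_{\sigma,R}(1/\dim V)$, because $\mathcal{K}$ has norm at most $\int k(z,w) \, dw$.

For the second term, choose $\qq \subset \mm$ such that $\rho$ is trivial on $\OO^1(\qq)$. The mean of $P_{\xi_1}$ over $\OO^1(\qq) \backslash \Hb^r$ is an invariant vector that is orthogonal to all invariant vectors, so it vanishes. Thus Theorem \ref{BBthm} applies to each coordinate of $P_{\xi_1}$. Let $\omega_s(x)$ be the spherical function on $\Hb$ of eigenvalue $s(1 - s)$. At the point $(s_j(1 - s_j))_j$ of the joint spectrum, $\mathcal{K}$ acts by
\[\int_{\Hb^r} k(z,w) \prod_{j = 1}^{r} \omega_{s_j}(d(z_j,w_j)) \, dw.\]
By Theorem \ref{BBthm}, we may take $1/2 \leq \Re(s_j) \leq \kappa$, in which case $|\omega_{s_j}(x)| \leq \omega_{\kappa}(x) \ll e^{(\kappa - 1)x}$. The norm of $\mathcal{K}$ on functions of mean zero is consequently
\[\ll \left(\int_{0}^{\infty} e^{-\sigma x} e^{(\kappa - 1)x} \sinh x \, dx\right)^r \ll (\sigma - \kappa)^{-r},\]
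independently of $R$ and $\qq$. Hence the second term is $O_{\sigma}(1)$.
\end{proof}

\section{Bounds for Galois Conjugates}

In this section and the next, we write
\[m = r - 1, \qquad u = \sum_{j = 2}^{r} u_j, \qquad \ell = L(\Gamma) - 1.\]
The function $u$ is $\Gamma$-invariant, takes values in $[0,m]$, and has mean $\ell$. We begin with a spectral form of Hoeffding's inequality.

\begin{lemma}[{Cf.~\cite{LP}}]\label{Schrodingerlemma}
For $t \geq 0$, the spectrum of $\Delta + tu$ on $L^2(\Gamma \backslash \Hb)$ is bounded above by $t\ell + t^2 m^2/(4\lambda_{\ast})$.
\end{lemma}

\begin{proof}
Normalise the measure on $\Gamma \backslash \Hb$ to have mass one. Let $\psi$ be a real function of norm one in the form domain of $\Delta$, and let $x$ be the norm of its projection onto the functions of mean zero. Then $\|\nabla \psi\|^2 \geq \lambda_{\ast} x^2$ and $\|\psi - 1\| \|\psi + 1\| = 2x$. By the Cauchy--Schwarz inequality,
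\[\int u \psi^2 - \ell = \int \left(u - \frac{m}{2}\right)(\psi^2 - 1) \leq \frac{m}{2} \|\psi - 1\| \|\psi + 1\| = mx.\]
It follows that
\[t \int u\psi^2 - \|\nabla \psi\|^2 \leq t\ell + tmx - \lambda_{\ast} x^2 \leq t\ell + \frac{t^2 m^2}{4\lambda_{\ast}}. \qedhere\]
\end{proof}

\begin{proposition}\label{conjugateprop}
For $0 < \beta \leq 1$, set
\begin{equation}\label{mudef}
A = \beta + 2m\beta^2, \qquad \mu = A\ell + \frac{m^2 A^2}{2\lambda_{\ast}}.
\end{equation}
Then for every $a > 1 + \mu$,
\begin{equation}\label{conjugatesum}
\sum_{\gamma \in \Gamma_0} e^{-a d_1(\gamma) + \beta D'(\gamma)} < \infty.
\end{equation}
\end{proposition}

\begin{proof}
Given $g_2,\ldots,g_r \in \SL_2(\R)$, define
\[h_j(z) = -\log \Im(g_j f_j(z)), \qquad h = \sum_{j = 2}^{r} h_j.\]
The function $-\log y$ has Laplacian $1$ and gradient of length $1$, while $g_j f_j$ is holomorphic with conformal factor $u_j$. Hence $\Delta h_j = |\nabla h_j|^2 = u_j$. This gives $\Delta h = u$ and $|\nabla h|^2 \leq mu$, and so
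\begin{equation}\label{supersolution}
\Delta e^{2\beta h} = \left(2\beta u + 4\beta^2 |\nabla h|^2\right) e^{2\beta h} \leq 2Au \, e^{2\beta h}.
\end{equation}

Let $Z_T$ be Brownian motion on $\Hb$ with generator $\Delta$, and let $\E_z$ denote expectation when $Z_0 = z$. Set $I_T = \int_{0}^{T} u(Z_t) \, dt$. By It\^{o}'s formula and \eqref{supersolution}, the process $\exp(2\beta h(Z_T) - 2AI_T)$ is a nonnegative local supermartingale, so its expectation is at most $e^{2\beta h(z)}$. The Cauchy--Schwarz inequality then shows that
\[\E_z \, e^{\beta h(Z_T)} \leq e^{\beta h(z)} \left(\E_z \, e^{2AI_T}\right)^{1/2}.\]
By the Feynman--Kac formula, $\E_z \, e^{2AI_T}$ is the value at $z$ of the $\Gamma$-invariant function $e^{T(\Delta + 2Au)} 1$. Lemma \ref{Schrodingerlemma} with $t = 2A$ shows that this function has norm $O(e^{2\mu T})$ in $L^2(\Gamma \backslash \Hb)$. If $U$ is the disc of radius one about $i$, we deduce that
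\begin{equation}\label{Busemannmoment}
\int_U \E_z \, e^{\beta h(Z_T)} \, dz \ll e^{\mu T}.
\end{equation}

For $w \in \Hb$, we have that
\[e^{d(i,w)} \leq 2\cosh d(i,w) = \frac{1}{\Im(w)} + \frac{1}{\Im(-1/w)}.\]
Since $\beta \leq 1$, the function
\[W(z) = \exp\left(\beta \sum_{j = 2}^{r} d(i,f_j(z))\right)\]
is therefore bounded by a sum of $2^m$ functions of the form $e^{\beta h}$. Applying \eqref{Busemannmoment} to each of them gives
\[\int_U \int_{\Hb} p_T(d(z,w)) W(w) \, dw \, dz \ll e^{\mu T}.\]
We multiply this by $e^{a(1 - a)T}$ and integrate over $T > 0$. As $a(a - 1) > \mu$, it follows from \eqref{Green} that
\[\int_{\Hb} e^{-a d(i,w)} W(w) \, dw < \infty.\]
Each $f_j$ is $1$-Lipschitz and satisfies $f_j(\gamma i) = \gamma_j i$. On $\gamma U$, the integrand is thus comparable to $e^{-a d_1(\gamma) + \beta D'(\gamma)}$. The discs $\gamma U$ have bounded overlap, and \eqref{conjugatesum} follows.
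\end{proof}

\section{The Spectral Gap for Groups with a Modular Embedding}

Fix a Dirichlet fundamental domain $\FF$ for $\Gamma_0$. For an irreducible congruence representation $(\rho,V)$, let $\HH_{\rho}$ be the Hilbert space of functions $F : \Hb \to V$ that satisfy $F(\gamma z) = \rho(\gamma) F(z)$ for all $\gamma \in \Gamma_0$ and are square-integrable on $\FF$. For $\qq \subset \mm$, there is a decomposition
\begin{equation}\label{decomposition}
L^2(\Gamma(\qq) \backslash \Hb) \cong \bigoplus_{\rho} \HH_{\rho}^{\oplus \dim \rho}
\end{equation}
compatible with $\Delta$, where $\rho$ runs over the irreducible representations of $\Gamma_0/\Gamma(\qq)$. On each $\HH_{\rho}$, the spectrum below $1/4$ consists of finitely many eigenvalues of finite multiplicity.

\begin{lemma}\label{limitlemma}
Let $c \leq 1/16$, and suppose that $\HH_{\rho}$ has an eigenvalue in $[0,c]$ for infinitely many irreducible congruence representations $\rho$. Then there is a bounded function $\phi : \Gamma_0 \to [0,\infty)$ such that
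\begin{align}
\sum_{\gamma \in \Gamma_0} \phi(\gamma)^2 e^{-\sigma D(\gamma)} & < \infty \qquad \text{for all $\sigma > \kappa$,} \label{converges}\\
\sum_{\gamma \in \Gamma_0} \phi(\gamma) e^{-s d_1(\gamma)} & = \infty \qquad \text{for all $s > 1/2$ with $s(1 - s) \geq c$.} \label{diverges}
\end{align}
\end{lemma}

\begin{proof}
Let $\rho_1,\rho_2,\ldots$ be distinct such representations, and let $F_n \in \HH_{\rho_n}$ be an eigenfunction of norm one and eigenvalue at most $c$. By Lemma \ref{dimlemma}, $\dim \rho_n \to \infty$.

We first find a bounded set $\Omega \subset \FF$, independent of $n$, such that
\begin{equation}\label{mass}
\int_{\Omega} \|F_n(z)\|^2 \, dz \geq \frac{1}{2}.
\end{equation}
If $\Gamma$ is cocompact, we take $\Omega = \FF$. Otherwise, choose smooth real functions $\chi_0,\chi_1$ on $\Gamma_0 \backslash \Hb$ with $\chi_0^2 + \chi_1^2 = 1$, where $\chi_0$ is compactly supported and $\chi_1$ is supported in disjoint horoball neighbourhoods of the cusps. By letting them vary slowly, we may arrange that $|\nabla \chi_0|^2 + |\nabla \chi_1|^2 \leq 1/16$. Hardy's inequality $\int |g|^2 y^{-2} \, dy \leq 4\int |g'|^2 \, dy$ in each cusp gives
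\begin{align*}
\frac{1}{4} \|\chi_1 F_n\|^2 & \leq \|\nabla(\chi_0 F_n)\|^2 + \|\nabla(\chi_1 F_n)\|^2 \\
& = \|\nabla F_n\|^2 + \int_{\FF} \left(|\nabla \chi_0|^2 + |\nabla \chi_1|^2\right) \|F_n(z)\|^2 \, dz \leq \frac{1}{8}.
\end{align*}
So \eqref{mass} holds when $\Omega$ is the part of $\FF$ lying over the support of $\chi_0$.

Now define
\[\phi_n(\gamma) = \int_{\Omega} \int_{\Omega} \left|\langle \rho_n(\gamma) F_n(w), F_n(z) \rangle\right| \, dw \, dz,\]
so that $0 \leq \phi_n(\gamma) \leq \vol(\Omega)$. After passing to a subsequence, $\phi_n$ converges pointwise on $\Gamma_0$ to a bounded function $\phi$. By the Cauchy--Schwarz inequality and Proposition \ref{matrixprop},
\[\sum_{\substack{\gamma \in \Gamma_0 \\ D(\gamma) \leq R}} \phi_n(\gamma)^2 e^{-\sigma D(\gamma)} \leq \vol(\Omega)^2 \left(C_{\sigma} + \frac{C_{\sigma,R}}{\dim \rho_n}\right).\]
Letting $n \to \infty$ and then $R \to \infty$ proves \eqref{converges}.

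Let $F_n^{\Omega} \in \HH_{\rho_n}$ be equal to $F_n$ on $\Gamma_0 \Omega$ and to zero elsewhere. The spectral theorem and \eqref{mass} imply that for $T > 0$,
\[\langle e^{T\Delta} F_n^{\Omega}, F_n^{\Omega} \rangle \geq e^{-cT} \left|\langle F_n^{\Omega}, F_n \rangle\right|^2 \geq \frac{1}{4} e^{-cT}.\]
The left-hand side is equal to
\[\sum_{\gamma \in \Gamma_0} \int_{\Omega} \int_{\Omega} p_T(d(z,\gamma w)) \langle \rho_n(\gamma) F_n(w), F_n(z) \rangle \, dw \, dz.\]
Let $\Omega$ lie within distance $R_0$ of $i$, and set $x_{\gamma} = \max\{d_1(\gamma) - 2R_0, 0\}$. Since $p_T$ is decreasing, the last expression is at most $\sum_{\gamma} p_T(x_{\gamma}) \phi_n(\gamma)$. For fixed $T$, the series $\sum_{\gamma} p_T(x_{\gamma})$ converges, and so dominated convergence gives
\begin{equation}\label{heatlower}
\frac{1}{4} e^{-cT} \leq \sum_{\gamma \in \Gamma_0} p_T(x_{\gamma}) \phi(\gamma).
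\end{equation}
We multiply \eqref{heatlower} by $e^{s(1 - s)T}$ and integrate over $T \geq 1$. The integral of the left-hand side diverges when $s(1 - s) \geq c$. On the right-hand side, \eqref{Green} and the bound $p_T(0) \ll e^{-T/4}$ show that
\[\int_{1}^{\infty} e^{s(1 - s)T} p_T(x_{\gamma}) \, dT \ll e^{-s d_1(\gamma)}\]
uniformly in $\gamma$. This proves \eqref{diverges}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Set
\[\eta = \frac{64}{39} - L(\Gamma), \qquad \beta = \frac{\eta \lambda_{\ast}}{2m^2},\]
so that $c(\Gamma) = \beta\eta/2$ and $\ell + \eta = (1 - \kappa)/\kappa = 25/39$. Since $\lambda_{\ast} \leq 1/4$, we have that
\[2m\beta \leq \frac{\eta}{4}, \qquad \beta \leq \frac{25}{312}, \qquad \beta\eta < 0.052.\]
In particular, $c(\Gamma) < 1/16$. The quantities in \eqref{mudef} satisfy $A \leq \beta(1 + \eta/4)$ and
\[\mu \leq \beta\ell + \frac{\beta\eta}{4} \left(\ell + \left(1 + \frac{\eta}{4}\right)^2\right) \leq \beta\ell + \frac{\beta\eta}{4} (1 + \ell + \eta) = \beta\ell + \frac{16}{39} \beta\eta.\]
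Define $s_0 = \kappa(1 + \beta + \mu)/(\kappa + \beta)$. As $\kappa/(\kappa + \beta) > 0.883$,
\[1 - s_0 = \frac{\kappa}{\kappa + \beta} \left(\beta(\ell + \eta) - \mu\right) \geq \frac{\kappa}{\kappa + \beta} \cdot \frac{23}{39} \beta\eta > 0.52 \, \beta\eta.\]
The number $s = 1 - 0.52 \, \beta\eta$ therefore satisfies
\begin{equation}\label{schoice}
s > s_0, \qquad s > 0.97, \qquad s(1 - s) > \frac{\beta\eta}{2} = c(\Gamma).
\end{equation}
Because $s > s_0$, we can choose $\sigma > \kappa$ and $a > 1 + \mu$ such that $s = \sigma(\beta + a)/(\sigma + \beta)$. With $\alpha = \beta/(\sigma + \beta) \in (0,1/2)$, we then have that
\[\alpha\sigma = (1 - \alpha)\beta, \qquad \alpha\sigma + (1 - \alpha) a = s.\]

Suppose that the eigenfunctions in the statement of the theorem span a space of infinite dimension. As $\Gamma(\qq\mm) \subset \Gamma(\qq)$, we need only consider ideals contained in $\mm$. By \eqref{decomposition}, infinitely many of the spaces $\HH_{\rho}$ have an eigenvalue in $[0,c(\Gamma)]$. Let $\phi$ be the function given by Lemma \ref{limitlemma}. It is bounded and $2\alpha < 1$, so that $\phi \ll \phi^{2\alpha}$. By H\"older's inequality,
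\[\sum_{\gamma \in \Gamma_0} \phi(\gamma) e^{-s d_1(\gamma)} \ll \left(\sum_{\gamma \in \Gamma_0} \phi(\gamma)^2 e^{-\sigma D(\gamma)}\right)^{\alpha} \left(\sum_{\gamma \in \Gamma_0} e^{-a d_1(\gamma) + \beta D'(\gamma)}\right)^{1 - \alpha}.\]
The right-hand side is finite by \eqref{converges} and \eqref{conjugatesum}, while the left-hand side is infinite by \eqref{diverges} and \eqref{schoice}. This contradiction proves the first assertion.

It follows that there is a nonzero ideal $\qq_0 \subset \mm$ such that all of these eigenfunctions are $\Gamma(\qq_0)$-invariant. Suppose that $\Gamma \subset \OO^1$ and that $\qq$ is coprime to $\qq_0$. By strong approximation for $B$, the group $\OO^1(\qq_0)$ surjects onto $\OO^1/\OO^1(\qq)$. By \eqref{strongapprox} at level $\qq\qq_0$, so does $\Gamma(\qq_0)$, and hence $\Gamma = \Gamma(\qq_0) \Gamma(\qq)$. An eigenfunction on $\Gamma(\qq) \backslash \Hb$ of eigenvalue at most $c(\Gamma)$ is therefore $\Gamma$-invariant. It must be constant, since $c(\Gamma) < \lambda_{\ast}$.
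\end{proof}

\begin{remark}
If the exponent $7/64$ towards the Ramanujan conjecture over $K$ is replaced by $\theta$, then the same argument with $\beta$ sufficiently small gives an explicit gap whenever $L(\Gamma) < 2/(1 + 2\theta)$. Under the Ramanujan conjecture, this would include $G_7$, $G_9$, and $G_{18}$, for which \eqref{Ltriangle} below gives $L = 9/5$, $13/7$, and $7/4$ respectively.
\end{remark}

\section{Triangle Groups and Veech Groups}

Let $\Gamma$ be a triangle group, namely the orientation-preserving subgroup of the group generated by the reflections in the sides of a hyperbolic triangle $\TT$, possibly with ideal vertices. The following fact is well known. We include a proof that allows for cusps.

\begin{lemma}[{Cf.~\cite[Chapter 8]{Bus}}]\label{trianglelemma}
For every triangle group $\Gamma$, we have that $\lambda_1(\Gamma) \geq 1/4$.
\end{lemma}

\begin{proof}
Suppose first that a real function $g \in H^1(\TT)$ vanishes on one side of $\TT$. Foliate $\TT$ by the geodesics from the opposite vertex, parametrised by arc length $x$. The area density is proportional to $J(x) = \sinh x$, or to $J(x) = e^x$ if the vertex is ideal, and in both cases $J \leq J'$. Integration by parts along each geodesic gives $\int g^2 J \leq \int g^2 J' \leq 2\int |g g'| J$. By the Cauchy--Schwarz inequality,
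\begin{equation}\label{Hardytriangle}
\int_{\TT} |\nabla g|^2 \geq \frac{1}{4} \int_{\TT} g^2.
\end{equation}

If $\lambda_1(\Gamma) < 1/4$, then it is the eigenvalue of a real eigenfunction $F$, which we may take to be even or odd under the reflections. An odd $F$ vanishes on the boundary of $\TT$, contrary to \eqref{Hardytriangle}. An even $F$ is a Neumann eigenfunction on $\TT$ of mean zero, so the set $\{z \in \TT : F(z) \neq 0\}$ has at least two components. The restriction of $F$ to a component, extended by zero, has Rayleigh quotient $\lambda_1(\Gamma)$. By \eqref{Hardytriangle}, each component must meet the interiors of all three sides. Two such components and the exterior of $\TT$, each joined to the three sides, would give a planar embedding of the graph $K_{3,3}$, which is impossible.
\end{proof}

\begin{proof}[Proof of Corollary \ref{trianglecor}]
By Lemma \ref{trianglelemma}, $\lambda_{\ast} = 1/4$. The modular embedding of a triangle group is constructed by Cohen and Wolfart \cite{CW}. The map $f_j$ is the Riemann map from $\TT$ to a hyperbolic triangle $\TT_j$ with Galois conjugate angles, continued by Schwarz reflection. Since $u_j$ is the Jacobian of $f_j$, its mean is $\vol(\TT_j)/\vol(\TT)$.

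For the signatures $(2,\infty,n)$ and $(2,3,n)$, we have that $K = \Q(\cos(2\pi/n))$. Its real places are indexed by the integers $1 \leq k < n/2$ coprime to $n$. The conjugate angles are $(\pi/2, 0, k\pi/n)$ and $(\pi/2, \pi/3, k\pi/n)$ respectively, and $B$ splits precisely when they sum to less than $\pi$. Therefore
\begin{equation}\label{Ltriangle}
L(G_n) = \sum_{\substack{1 \leq k < n/2 \\ (k,n) = 1}} \frac{n - 2k}{n - 2}, \qquad L(2,3,n) = \sum_{\substack{1 \leq k < n/6 \\ (k,n) = 1}} \frac{n - 6k}{n - 6},
\end{equation}
and $r$ is the number of terms in the sum.

For $G_5$, $G_8$, $G_{10}$, and $G_{12}$, we find that $r = 2$ and that $L$ is equal to $4/3$, $4/3$, $3/2$, and $6/5$. The corresponding values of \eqref{cdef} are $(1/13)^2$, $(1/13)^2$, $(11/312)^2$, and $(43/390)^2$. For $G_5$, we may take $\OO$ to be the ring of $2 \times 2$ matrices over $\Z[(1 + \sqrt{5})/2]$, so the second assertion of Theorem \ref{mainthm} applies. For signature $(2,3,n)$, the values are as follows.
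\[\renewcommand{\arraystretch}{1.4}
\begin{array}{c|ccccccccc}
n & 13, 20 & 36 & 22 & 15, 42, 60 & 26 & 17, 28 & 21 & 48 & 19, 32 \\ \hline
r & 2 & 2 & 2 & 2 & 2 & 2 & 2 & 3 & 3 \\
L & \frac{8}{7} & \frac{6}{5} & \frac{5}{4} & \frac{4}{3} & \frac{7}{5} & \frac{16}{11} & \frac{8}{5} & \frac{11}{7} & \frac{21}{13}
\end{array}\]
Each value of $L$ is less than $64/39$. For $n = 13$, we obtain $c(\Gamma) = (34/273)^2 > 1/65$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Veechcor}]
These groups lie in Hilbert modular groups of real quadratic fields and have modular embeddings, so that $r = 2$. The mean of $u_2$ is the invariant denoted by $\lambda_2$ in \cite[Section 1]{MZ}, where its values, due to Bainbridge and M\"oller, are recorded. It is $1/3$ for the genus two curves arising from a double zero, and $1/5$ or $1/7$ for the Prym curves. In these cases $64/39 - L(\Gamma) \geq 4/13$, and so $c(\Gamma) \geq 4\lambda_{\ast}/169$. The only other nonarithmetic Teichm\"uller curve in genus two is the exceptional curve over $\Q(\sqrt{5})$, for which the mean is $1/2$ and $L(\Gamma) = 3/2 < 64/39$.
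\end{proof}

\end{document}
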